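\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\K}{\mathcal K}
\newcommand{\A}{\mathcal A}

\title[Uniqueness beyond the critical mass]{Mean field equations on the square torus:\\ uniqueness of solutions beyond the critical mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract}: Struwe and Tarantello proved in 1998 that the mean field equation on the square torus has a non-constant solution for every $\rho\in(8\pi,4\pi^2)$. We prove that this solution is unique up to translations on the whole interval, with no assumption of symmetry, energy or blow-up. It has Morse index one and is non-degenerate modulo translations, and it describes an analytic curve from a one-point blow-up at $8\pi$ to the constant solution at $4\pi^2$. More generally, we classify all solutions with $\rho\le13\pi$. The main new tools are the absolute monotonicity of solutions in the variables $\cos x$, $\cos y$, and a sliding argument for their Taylor coefficients.
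\end{quote}

\section{Introduction}
This paper is about the mean field equation
\begin{equation}\label{mf}
\Delta u+\rho\left(\frac{e^u}{\int_Te^u}-\frac1{|T|}\right)=0,\qquad\rho>0,
\end{equation}
on a flat torus $T$. Solutions which differ by a constant are identified. Unless stated otherwise, $T=(\mathbb R/2\pi\mathbb Z)^2$ is the square torus, with coordinates $(x,y)$.

Equation \eqref{mf} describes equilibria of point vortices \cite{clmp} and a limit of Chern--Simons--Higgs condensates \cite{t}. Its solutions are the critical points of
\[
J_\rho(u)=\frac12\int_T|\nabla u|^2-\rho\log\int_Te^u,\qquad\int_Tu=0,
\]
and $J_\rho$ is bounded below exactly when $\rho\le8\pi$. That range is well understood. After the work of Cabr\'e, Lucia and Sanch\'on \cite{cls} and of Lin and Lucia \cite{ll1,ll2}, Gui and Moradifam proved the following result. It was extended to arbitrary flat tori in \cite{gghl}.

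\begin{thmA}[\cite{gm2}]
On a rectangular torus, a solution of \eqref{mf} with $\rho\le8\pi$ depends on at most one of the two coordinates. On the square torus it is constant.
\end{thmA}

Much less is known for $\rho>8\pi$. On the square torus the constant remains a strict local minimizer for $\rho<4\pi^2$, and Struwe and Tarantello \cite{st} obtained a second solution for all $\rho\in(8\pi,4\pi^2)$ by a mountain pass argument. The available uniqueness results are local. Starting from the estimates of Chen and Lin \cite{cl}, Bartolucci, Jevnikar, Lee and Yang \cite{bjly} proved uniqueness of solutions blowing up at a non-degenerate configuration. On a torus every configuration is degenerate. Bartolucci, Gui, Hu, Jevnikar and Yang \cite{bghjy} overcame this for evenly symmetric solutions which blow up at the origin and at a half period; see also \cite{cgh}. These results concern solutions that are already known to concentrate, with $\rho$ in an unspecified neighbourhood of $8\pi\mathbb N$. If the constant $1/|T|$ is replaced by a Dirac mass, solutions can be counted by means of the Lam\'e equation \cite{cz1}, but no such reduction is available for \eqref{mf}.

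Our main result answers the global question on the square torus. To our knowledge, it is the first determination of all solutions of \eqref{mf} on a torus for some $\rho>8\pi$. Note that $4\pi^2<13\pi$.

\begin{theorem}\label{th1}
Let $8\pi<\rho\le13\pi$. Up to translations, the non-constant solutions of \eqref{mf} on the square torus are as follows.
\begin{itemize}
\item[(1)] If $\rho<4\pi^2$, there is exactly one.
\item[(2)] If $\rho=4\pi^2$, there is none.
\item[(3)] If $\rho>4\pi^2$, there are exactly two, of the form $f_\rho(x)$ and $f_\rho(y)$.
\end{itemize}
\end{theorem}

We call $u$ a \emph{one-peak solution} if it is even in $x$ and in $y$, and
\[
u_x<0\ \text{ for }0<x<\pi,\qquad u_y<0\ \text{ for }0<y<\pi .
\]
These solutions can be classified for all values of $\rho$.

\begin{theorem}\label{th2}
A one-peak solution exists if and only if $8\pi<\rho<4\pi^2$, and it is then unique. Denote it by $u_\rho$, normalized by $\int_Te^{u_\rho}=\rho$.
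\begin{itemize}
\item[(1)] $u_\rho(x,y)=u_\rho(y,x)=U(\cos x,\cos y)$, where all partial derivatives of $U$ of positive order are positive on $[-1,1]^2$.
\item[(2)] $u_\rho$ has Morse index one, and the kernel of $J_\rho''$ at $u_\rho$ is spanned by $\partial_xu_\rho$ and $\partial_yu_\rho$.
\item[(3)] The curve $\rho\mapsto u_\rho$ is real analytic. It tends to a constant as $\rho\uparrow4\pi^2$, and $e^{u_\rho}\rightharpoonup8\pi\delta_0$ as $\rho\downarrow8\pi$.
\end{itemize}
\end{theorem}

Let us describe the proof. Below $8\pi$, uniqueness comes from Bol's inequality or from the sphere covering inequality \cite{gm1}: each nodal domain costs a definite amount of mass, and there is not enough mass. We use this idea only to reduce Theorem \ref{th1} to Theorem \ref{th2}. We follow the reflection argument of \cite{gm2}, and gain the range $8\pi<\rho\le13\pi$ by charging annular nodal domains as well. A different Bol inequality on cylinders was used by Chen and Zhang \cite{cz2} for singular equations with small mass.

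Theorem \ref{th2} needs other ideas. We first show that a one-peak solution is an absolutely monotone function $U$ of $X=\cos x$ and $Y=\cos y$. The equation then becomes a system with positive coefficients for the Taylor coefficients of $U$ at its minimum point. Sliding along the family $U(X,tY)$ inside a suitable cone of power series, we obtain the symmetry in the diagonal. We also obtain an ordering of the coefficients, which yields a differential inequality for $u$ on the axis $y=0$. From it we deduce that the linearized operator has at most two non-positive eigenvalues in the symmetric class. An identity for the Schwarzian differential shows that two eigenvalues are negative. Hence every one-peak solution is non-degenerate in that class, and continuation from $\rho=4\pi^2$ completes the proof.

We record two consequences. The first gives the global continuation of one of the families constructed in \cite{bghjy}.

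\begin{corollary}\label{c1}
For each $\rho\in(16\pi,8\pi^2)$ there is, up to translations, exactly one non-constant solution of \eqref{mf} with period $(\pi,\pi)$. These solutions form an analytic curve. It begins with the evenly symmetric solutions blowing up at $(0,0)$ and $(\pi,\pi)$, and it ends at the constant solution.
\end{corollary}

The second counts the steady states of the chemotaxis model of \cite{jl} in a square.

\begin{corollary}\label{c2}
Consider \eqref{mf} in a square with the Neumann boundary condition. If $2\pi<\rho<\pi^2$, there are exactly four non-constant solutions, one with its maximum at each corner.
\end{corollary}

The number $13\pi$ comes only from the inequality on annuli. The two-point blow-up solutions of \cite{bghjy} show that it cannot be replaced by a number larger than $16\pi$. We do not settle the range $13\pi<\rho\le16\pi$, nor the case of other tori.

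Section 2 collects known facts. Section 3 contains the symmetry results and Section 4 the non-degeneracy. The theorems and corollaries are proved in Section 5.

\section{Preliminaries}
We normalize solutions by $\int_Te^u=\rho$, so that
\begin{equation}\label{eq}
\Delta u+e^u=\lambda,\qquad\lambda=\frac{\rho}{4\pi^2}.
\end{equation}
Solutions are real analytic. We write
\[
L=\Delta+e^u,\qquad\Q(\phi)=\int\big(|\nabla\phi|^2-e^u\phi^2\big),
\]
and we denote by $C=(0,\pi)\times(\mathbb R/2\pi\mathbb Z)$ the half torus and by $\Omega=\{0<y<x<\pi\}$ the fundamental triangle. A function on $T$ is called \emph{symmetric} if it is even in $x$ and in $y$ and invariant under $x\leftrightarrow y$.

\begin{thmB}[\cite{li}]
Let $u_n$ solve \eqref{eq} with $\rho_n\to\rho>0$. Along a subsequence, either $u_n$ converges smoothly, or $\rho\in8\pi\mathbb N$ and $e^{u_n}$ converges to a sum of Dirac masses of weight $8\pi$, located at the blow-up points.
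\end{thmB}

One-dimensional solutions were studied in \cite{rt}. They have the form $\log\lambda+F(\sqrt\lambda\,x)$ with $F''+e^F=1$. The minimal period of $F$ increases strictly from $2\pi$ to $\infty$ with the amplitude \cite{sch}. This gives the following.

\begin{lemma}\label{1d}
Equation \eqref{eq} has no non-constant solution depending only on $x$ if $\lambda\le1$. It has exactly one, up to translations, if $1<\lambda\le4$.
\end{lemma}

We shall use Bernstein's theorem \cite[Chapter IV]{wid}: if $f\in C^\infty([a,b])$ and $f^{(n)}\ge0$ for all $n\ge1$, then the Taylor series of $f$ at $a$ converges to $f$ on $[a,b]$. By restriction to segments, the same holds on a rectangle for the series at its lower left corner.

Finally, let $u$ be a one-peak solution. Then $-u_x$ is positive in $C$, vanishes on $\partial C$ and satisfies $Lu_x=0$. Thus it is a first Dirichlet eigenfunction, and
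\begin{equation}\label{odd}
\Q\ge0\ \text{ on }H^1_0(C),\quad\text{with equality only on }\mathbb Ru_x .
\end{equation}
In particular, $L$ satisfies the maximum principle in $\Omega$.

\section{Symmetry of Solutions}
The plan of this section is the following:
\begin{itemize}
\item[(1)] prove a sphere covering inequality for annuli in $C$;
\item[(2)] deduce that two-dimensional solutions with $\rho\le13\pi$ have one peak;
\item[(3)] show that one-peak solutions are absolutely monotone and symmetric.
\end{itemize}

\subsection{A covering inequality on annuli.}
A Jordan curve in $C$ is \emph{essential} if it does not bound a disc in $C$. An open set $\omega\subset C$ is \emph{filled} if it contains every disc of $C$ bounded by a Jordan curve in $\omega$. If $\omega\Subset C$ is smooth and filled, each of its components is a disc or an annulus with essential boundary curves. Put
\[
\sigma_0=\Big(1+2\sum_{j\ge1}\frac{\pi j}{\sinh\pi j}\Big)^{-1}=\frac1{1.594\ldots}>\frac58 .
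\]
For a filled set we let $\sigma=\sigma_0$ if it contains an essential curve, and $\sigma=1$ otherwise.

\begin{lemma}\label{carl}
If $\omega\Subset C$ is smooth and filled, and $h\in C^\infty(\overline\omega)$ is subharmonic, then
\[
\Big(\int_{\partial\omega}e^{h/2}\Big)^2\ge4\pi\sigma\int_\omega e^h .
\]
\end{lemma}

\begin{proof}
We may assume that $\omega$ is connected and $h$ is harmonic. For a disc this is Carleman's inequality \cite{car}. The statement is conformally invariant if $e^h$ is treated as a density. By monotonicity of the modulus, in the annular case we may therefore take $\omega=\{|\operatorname{Re}\zeta|<b/2\}/2\pi i\mathbb Z$ with $b\le\pi$.

Write $e^h=|g|^4$ with $g=\sum_{k\in\alpha+\mathbb Z}g_ke^{k\zeta}$ and $\alpha\in\mathbb R$. Then
\[
\ell:=\int_{\partial\omega}e^{h/2}=4\pi\sum_k|g_k|^2\cosh bk,\qquad
\int_\omega e^h=2\pi\sum_{n\in2\alpha+\mathbb Z}\frac{\sinh bn}n\Big|\sum_kg_kg_{n-k}\Big|^2 .
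\]
With the obvious meaning for $n=0$, we have
\[
\sum_k\frac{\sinh bn}{n\cosh bk\,\cosh b(n-k)}=\frac1n\int_0^n\sum_k\frac{b\,dt}{\cosh^2b(k-t)}
\le2+4\sum_{j\ge1}\frac{\pi^2j/b}{\sinh(\pi^2j/b)}\le\frac2{\sigma_0},
\]
by the Poisson summation formula. The Cauchy--Schwarz inequality now gives $\int_\omega e^h\le4\pi\sigma_0^{-1}(\ell/4\pi)^2$.
\end{proof}

The next proof follows the classical derivation of Bol's inequality \cite{ban,suz}, and then the proof of the sphere covering inequality by Gui, Hang and Moradifam \cite{ghm}.

\begin{lemma}\label{sci}
Let $u_1,u_2$ solve \eqref{eq}, and let $D\subset C$ be a filled domain with $u_2>u_1$ in $D$ and $u_2=u_1$ on $\partial D$. Then $\int_D(e^{u_1}+e^{u_2})\ge8\pi\sigma$.
\end{lemma}

\begin{proof}
By the minimum principle, the superlevel sets of a superharmonic function on a filled set are filled. The functions $\eta$ and $w$ below are strictly superharmonic. Hence their critical sets are null, and their distribution functions are absolutely continuous.

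Let $\omega\Subset D$ be smooth and filled. Write $u_1=h+\eta$, where $-\Delta\eta=e^{u_1}$ in $\omega$ and $\eta=0$ on $\partial\omega$. Then $\Delta h=\lambda>0$. Put $m(t)=\int_{\{\eta>t\}}e^{u_1}$ and $a(t)=\int_{\{\eta>t\}}e^h$. We have $m'=e^ta'$ and $m=\int_{\{\eta=t\}}|\nabla\eta|$. The coarea formula, the Cauchy--Schwarz inequality and Lemma \ref{carl} give $-mm'\ge4\pi\sigma e^ta$. Integrating, we find $\frac12m(0)^2\ge4\pi\sigma(m(0)-a(0))$. By Lemma \ref{carl} again,
\begin{equation}\label{bol}
\Big(\int_{\partial\omega}e^{u_1/2}\Big)^2\ge4\pi\sigma\,m(0)-\tfrac12m(0)^2 .
\end{equation}

Now let $w=u_2-u_1$ and $m_i(t)=\int_{D\cap\{w>t\}}e^{u_i}$. Then $m_2'=e^tm_1'$ and $m_2-m_1=\int_{D\cap\{w=t\}}|\nabla w|$. In the same way, \eqref{bol} gives $-(m_2-m_1)m_1'\ge4\pi\sigma m_1-\frac12m_1^2$, that is,
\[
-\tfrac12\big(m_2^2-e^tm_1^2\big)'\ge4\pi\sigma e^tm_1 .
\]
Integrate over $t>0$ and divide by $\int_0^\infty e^tm_1\,dt=m_2(0)-m_1(0)$.
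\end{proof}

\subsection{Reduction to one-peak solutions.}

\begin{proposition}\label{red}
If $\rho\le13\pi$, every solution with $u_x\not\equiv0$ and $u_y\not\equiv0$ is a translate of a one-peak solution.
\end{proposition}

\begin{proof}
We claim that if $u_x(x_0,y_0)=0$, then $u$ is even about the line $x=x_0$. Take $x_0=0$ and suppose that $w=u(x,y)-u(-x,y)\not\equiv0$. This analytic function solves a linear equation $\Delta w+cw=0$, vanishes on $\partial C$, and has finitely many nodal domains. Its leading term at $p=(0,y_0)$ is a harmonic polynomial, odd in $x$, of degree at least two. So there are nodal domains $D_+,D_-\subset C$ of opposite signs with $p$ in their closures.

They cannot both contain essential curves, since one of these curves would separate the other from $p$. Let $\widehat D_\pm$ be the union of $D_\pm$ with all discs of $C$ bounded by its Jordan curves. Since $D_\pm$ reach $\partial C$, neither meets such a disc of the other, and so $\widehat D_+\cap\widehat D_-=\emptyset$.

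A nodal domain which is not filled encloses another one in a disc. Iterating, it encloses a filled nodal domain without essential curves. Hence each of $\widehat D_\pm$ contains a filled nodal domain, and $\sigma=1$ for at least one of the two. By Lemma \ref{sci},
\[
\rho=\int_C\big(e^{u(x,y)}+e^{u(-x,y)}\big)\ge8\pi(1+\sigma_0)>13\pi .
\]
This contradiction proves the claim.

Let $2\pi/k$ and $2\pi/l$ be the minimal periods of $u$ in $x$ and $y$, and move a maximum point to the origin. By the claim, $u$ is even in $x$, and $u_x$ vanishes exactly for $x\in\frac\pi k\mathbb Z$. The same holds for $y$. If $kl\ge2$, then $u$ solves \eqref{mf} on a rectangular torus with parameter $\rho/kl<8\pi$, contrary to Theorem A. Thus $k=l=1$.
\end{proof}

\subsection{Absolute monotonicity.}
From now until the end of Section 4, $u$ is a one-peak solution and $\rho>0$ is arbitrary. Write $u=U(X,Y)$ with $X=\cos x$ and $Y=\cos y$. Then $U$ is analytic near $[-1,1]^2$, and
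\[
\A U+e^U=\lambda,\qquad\A=(1-X^2)\partial_X^2-X\partial_X+(1-Y^2)\partial_Y^2-Y\partial_Y .
\]
For $i+j\ge1$, the derivative $U_{ij}=\partial_X^i\partial_Y^jU$ satisfies
\begin{equation}\label{Aij}
\A_{ij}U_{ij}+\partial_X^i\partial_Y^je^U=0,\qquad\A_{ij}=\A-2iX\partial_X-2jY\partial_Y-i^2-j^2 .
\end{equation}

\begin{lemma}\label{am}
$U_{ij}>0$ on $[-1,1]^2$ whenever $i+j\ge1$.
\end{lemma}

\begin{proof}
By Hopf's lemma, $U_X=-u_x/\sin x>0$ on the closed square, and likewise $U_Y>0$. Let $i+j\ge2$, say with $i\ge1$, and assume the statement for all lower orders. Then $P=\partial_X^i\partial_Y^je^U-e^UU_{ij}$ is positive. By \eqref{Aij}, the function $\psi=\sin^ix\,\sin^jy\;U_{ij}$ solves
\[
-L\psi+\Big(\frac{i(i-1)}{\sin^2x}+\frac{j(j-1)}{\sin^2y}\Big)\psi=P\sin^ix\,\sin^jy .
\]
Consider this equation in $C$ if $j=0$, and in $(0,\pi)^2$ if $j\ge1$. In both cases the right side is positive and $\psi$ vanishes on the boundary. Testing with the negative part of $\psi$ and using \eqref{odd}, we get $U_{ij}\ge0$.

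A zero of $U_{ij}$ in $[-1,1]^2$ would be a minimum point, and $\A_{ij}U_{ij}\ge0$ there. This holds also on the boundary, where the normal second order coefficient vanishes and the drift points inwards. But at such a point $\A_{ij}U_{ij}=-P<0$.
\end{proof}

\subsection{Symmetry in the diagonal.}
We identify an array $c=(c_{ij})_{i,j\ge0}$ with the formal series $\sum c_{ij}\xi^i\eta^j/(i!j!)$, and we put $c^*_{ij}=c_{ji}$. Let $\K$ be the convex cone of non-negative arrays such that
\begin{equation}\label{K}
c_{ij}\le c_{kl}\qquad\text{whenever }\ i+j=k+l,\quad i<k\le j .
\end{equation}
For $c=c^*$ this is the familiar condition of Schur concavity: the entries increase towards the middle of each antidiagonal. The cone is closed under entrywise limits.

\begin{lemma}\label{cone}
$\K$ is closed under products of series. It is preserved by the maps
\[
(Bc)_{ij}=(2i+1)c_{i+1,j}+(2j+1)c_{i,j+1},\qquad(Sc)_{ij}=c_{i,j+2},
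\]
and by division of the entries with $i+j\ge1$ by $i^2+j^2$.
\end{lemma}

\begin{proof}
Let $i,j,k,l$ be as in \eqref{K}. Then $k^2+l^2\le i^2+j^2$ and $ij\le kl$. The assertions on $S$ and on division follow at once. For $B$ and $k=j$, use $c_{i+1,j}\le c_{j,i+1}$ and $c_{i,j+1}\le c_{j+1,i}$. For $B$ and $k<j$, use
\[
c_{i,j+1}\le c_{i+1,j}\le\min\{c_{k+1,l},c_{k,l+1}\}
\]
and the fact that the two weights in $B$ have the same sum at $(i,j)$ and at $(k,l)$.

We turn to products. Since $(\xi c)_{ij}=i\,c_{i-1,j}$ and $(\xi\eta c)_{ij}=ij\,c_{i-1,j-1}$, multiplication by $\xi$ and by $\xi\eta$ preserves $\K$. Hence $\mathcal R\K\subset\K$, where $\mathcal R$ is the set of non-negative arrays supported in $\{i>j\}$. Every $c\in\K$ is the sum of an element of $\mathcal R$ and of the array $a_{ij}=\min\{c_{ij},c_{ji}\}$, and $a=a^*\in\K$.

It remains to multiply $a=a^*$ and $b=b^*$ in $\K$. A non-negative array $a=a^*$ belongs to $\K$ if and only if $(\partial_\eta-\partial_\xi)a$ has non-negative entries for $i>j$. So $(\partial_\eta-\partial_\xi)a=r_a-r_a^*$ with $r_a\in\mathcal R$, and similarly for $b$. Then
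\[
(\partial_\eta-\partial_\xi)(ab)=e-e^*,\qquad e=r_ab+r_ba\in\K .
\]
By \eqref{K} this array has non-negative entries for $i>j$. Thus $ab\in\K$.
\end{proof}

The next argument has the form of the sliding method \cite{bn}, with $\K$ in place of the cone of positive functions.

\begin{proposition}\label{diag}
The solution $u$ is symmetric, and
\begin{equation}\label{H}
U_X-U_Y=(Y-X)H,
\end{equation}
where $H$ is positive and strictly increasing in each variable on $[-1,1]^2$.
\end{proposition}

\begin{proof}
For $0<t\le1$, the function $U^t(X,Y)=U(X,tY)$ solves
\[
\A U^t+\epsilon\,\partial_Y^2U^t+e^{U^t}=\lambda,\qquad\epsilon=t^{-2}-1\ge0 .
\]
Let $c^t_{00}=0$, and let $c^t_{ij}=t^jU_{ij}(-1,-t)>0$ for $i+j\ge1$. These are the derivatives of $U^t$ at $(-1,-1)$. Differentiating the equation at that point, we find $c^t=\mathcal F(c^t)$, where $\mathcal F(c)_{00}=0$ and
\begin{equation}\label{F}
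\mathcal F(c)_{ij}=\frac{(Bc)_{ij}+\epsilon(Sc)_{ij}+\kappa(\exp c)_{ij}}{i^2+j^2},\qquad\kappa=e^{U(-1,-t)} .
\end{equation}
On non-negative arrays with $c_{00}=0$, the map $\mathcal F$ is increasing for the entrywise order. It preserves $\K$ by Lemma \ref{cone}. Fix an integer $n>2e^{\max u}$, independent of $t$.

\medskip
\noindent\textbf{Step 1.} \emph{If $c^t$ satisfies \eqref{K} for $i+j\le n$, then $c^t\in\K$.}

Let $\Pi$ be the projection onto the entries with $i+j>n$. Define $a^0=c^t-\Pi c^t$ and $a^{p+1}=a^0+\Pi\mathcal F(a^p)$. These arrays lie in $\K$, increase with $p$, and are bounded by $c^t$. Let $a\in\K$ be their limit. The array $d=c^t-a\ge0$ is supported in $\{i+j>n\}$, and $\exp c^t-\exp a\le d\exp c^t$. Hence, for all $i,j$,
\begin{equation}\label{d}
(i^2+j^2)d_{ij}-(Bd)_{ij}-\epsilon(Sd)_{ij}\le\kappa(d\exp c^t)_{ij}.
\end{equation}
Put $R=1+1/t\ge2$, so that $\epsilon=R(R-2)$. We multiply \eqref{d} by $\omega_{ij}=2^iR^j/(i!j!)$ and sum. All sums converge, by Lemma \ref{am} and Bernstein's theorem for $U$ and its derivatives on $[-1,1]\times[-t,1]$. The same theorem gives $\sum\omega_{ij}c^t_{ij}=U(1,1)-U(-1,-t)$. On the left, the coefficient of $\omega_{ij}d_{ij}$ is
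\[
i^2+j^2-\frac{i(2i-1)}2-\frac{j(2j-1)}R-\frac{\epsilon j(j-1)}{R^2}=\frac i2+j-\frac jR\ge\frac{i+j}2 .
\]
Thus $\frac n2\sum\omega_{ij}d_{ij}\le e^{\max u}\sum\omega_{ij}d_{ij}$, and $d=0$.

\medskip
\noindent\textbf{Step 2.} \emph{If $c^t\in\K$, then \eqref{K} is strict for $k<j$. If $t<1$, it is also strict for $k=j$.}

The numerator in \eqref{F} is positive, and each of its three terms satisfies \eqref{K}. For $k<j$ we have $k^2+l^2<i^2+j^2$, which proves the first assertion. In particular $c^t_{i,j+2}<c^t_{j,i+2}$ for $i<j$. If $t<1$, the term $\epsilon Sc^t$ therefore gives $c^t_{ij}<c^t_{ji}$.

\medskip
\noindent\textbf{Step 3.} The set of $t\in(0,1)$ with $c^t\in\K$ is relatively closed, and it is open by Steps 1 and 2. It contains all small $t$ by Step 1, because $c^t_{ij}/c^t_{kl}=O(t^{j-l})$ and $l<j$ in \eqref{K}. So it is all of $(0,1)$, and $c:=c^1\in\K$. The same argument for $u(y,x)$ gives $c^*\in\K$. Hence $c=c^*$, and $u$ is symmetric.

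Finally, let $\xi=1+X$ and $\eta=1+Y$. By Bernstein's theorem,
\[
U_X-U_Y=\sum_{i<j}\frac{c_{i+1,j}-c_{i,j+1}}{i!\,j!}\,(\xi^i\eta^j-\xi^j\eta^i).
\]
The coefficients are positive by Step 2. Dividing by $\eta-\xi$, we see that $H$ is a power series in $\xi,\eta$ with positive coefficients.
\end{proof}

\begin{corollary}\label{lam}
If a one-peak solution exists, then $\lambda<1$.
\end{corollary}

\begin{proof}
Multiply \eqref{eq} by $u_x\sin x$ and integrate, using $\int_Te^u\cos x=\int_Tu\cos x$. Together with the symmetry of $u$, this gives
\[
(1-\lambda)\int_Tu\cos x=\frac12\int_T(u_y^2-u_x^2)X=\frac14\int_T(u_x^2-u_y^2)(Y-X).
\]
By \eqref{H}, the last integrand equals
\[
\tfrac12(Y-X)^2\Big[(X+Y)(U_X^2+U_Y^2)+(2-X^2-Y^2)(U_X+U_Y)H\Big].
\]
The second term has positive integral. So does the first: the map $(X,Y)\mapsto(-Y,-X)$ preserves the measure and $Y-X$, reverses the sign of $X+Y$, and decreases $U_X^2+U_Y^2$ where $X+Y>0$, by Lemma \ref{am}. Since $\int_Tu\cos x=-\int_Tu_x\sin x>0$, we obtain $\lambda<1$.
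\end{proof}

\section{Non-degeneracy of One-peak Solutions}
Let $0=\mu_1<\mu_2\le\mu_3\le\cdots$ be the eigenvalues of $-\Delta\phi=\mu e^u\phi$ on symmetric functions. This section is devoted to the following result.

\begin{proposition}\label{nd}
Every one-peak solution satisfies $\mu_2<1<\mu_3$. In particular, $L$ is invertible on symmetric functions.
\end{proposition}

\subsection{The second eigenvalue.}
Let $\partial=\partial_x-i\partial_y$ and $\bar\partial=\partial_x+i\partial_y$. The Schwarzian differential $\Phi=\partial^2u-\frac12(\partial u)^2$ is holomorphic for Liouville's equation. For \eqref{eq} it satisfies $\bar\partial\Phi=-\lambda\,\partial u$. It has mean zero, because $u$ is symmetric. Let $\bar u$ be the mean of $u$. By Parseval's identity,
\[
\int_T|\Phi|^2=\lambda^2\int_T(u-\bar u)^2\le\lambda^2\int_T|\nabla u|^2 .
\]
On the other hand, integration by parts gives
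\[
\int_T|\Phi|^2=\int_T\Big((\Delta u)^2+2|\nabla u|^2\Delta u+\tfrac14|\nabla u|^4\Big).
\]
Take $\phi=2e^{u/2}$. Using $e^u=\lambda-\Delta u$ and Corollary \ref{lam}, we obtain
\[
\int_T\big(e^{-u}(\Delta\phi)^2-|\nabla\phi|^2\big)=\int_T\big(|\Phi|^2-\lambda|\nabla u|^2\big)<0 .
\]
The left side is $\sum_j\mu_j(\mu_j-1)\phi_j^2$, where $\phi_j$ are the coefficients of $\phi$ in an orthonormal eigenbasis. Hence $\mu_2<1$.

\subsection{Estimates on the axis.}
For $0\le x\le\pi$ we put
\begin{gather*}
v(x)=e^{u(x,0)},\qquad g(x)=-xu_x(x,0)\ge0,\qquad M(x)=\int_0^xrv(r)\,dr,\qquad N(x)=x^2v(x),\\
s=\frac{x^2}{\pi^2},\qquad q=1-s,\qquad\tau=\frac N{\pi^2},\qquad K=1+\frac1{3(1-\tau)} .
\end{gather*}
Each of $x$, $s$, $M$ will serve as an independent variable. We have
\begin{equation}\label{ode}
\frac{dN}{dM}=2-g,\qquad\frac{ds}{dM}=\frac{2s}N .
\end{equation}

\begin{lemma}\label{axis}
For $0<x<\pi$ we have $\tau<1$ and
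\begin{equation}\label{ax}
q(M-5s)\le g\le M,\qquad K\le\frac54+\frac1{3q}.
\end{equation}
\end{lemma}

\begin{proof}
The function $xu_y-yu_x$ is annihilated by $L$ in $\Omega$. It vanishes for $y=0$ and for $y=x$, and it is non-positive for $x=\pi$. By the maximum principle it is non-positive in $\Omega$. Differentiating at $y=0$, we get $xu_{yy}\le u_x$ on the axis. Hence $(xu_x)_x\ge x\Delta u\ge-xv$ there, and $g\le M$.

Let $\theta=x/2$ and $E=-u_{xx}-u_x/\sin x$, evaluated at $y=0$. There $u_{yy}=-U_Y$, so \eqref{H} gives
\[
E=v-\lambda+2H(X,1)\sin^2\theta,\qquad E=(1+X)U_X-(1-X^2)U_{XX}.
\]
The second formula shows that $E(\pi)=0$. Therefore $2H(X,1)\ge2H(-1,1)=\lambda-v(\pi)\ge\lambda-v(x)$. As $H>0$, we find $v(\pi)<\lambda$ and
\begin{equation}\label{E}
E\ge\max\{v-\lambda,\ (v-\lambda)\cos^2\theta\}.
\end{equation}
Since $\sin\theta\cos\theta\le\theta\le\tan\theta$, it follows that $(-u_x\tan\theta)_x=E\tan\theta\ge\theta(v-\lambda)$. Integrating, and using $\lambda\pi^2<10$, we get $g\ge(M-5s)\,\theta\cot\theta$. The function $\theta\cot\theta$ is concave in $s$, with values $1$ and $0$ at the endpoints, so it is at least $q$. Since also $g\ge0$, the lower bound for $g$ follows.

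Next we claim that $v\sin^2\theta\le1$. This holds at $x=0$ and at $x=\pi$. At an interior maximum point, $U_X=1/(2\sin^2\theta)$. Then \eqref{E} and $U_{XX}>0$ give $v\le1+(1+X)U_X=1/\sin^2\theta$, which proves the claim.

Thus $\tau\le s/\sin^2\theta$. The product formula for the cosine gives
\[
\cos^2\theta\le q^2e^{-(\pi^2/4-2)s}\le\frac{q^2}{1+s/3},\qquad\text{so that}\qquad\sin^2\theta-s\ge\frac{4qs}{3+s}.
\]
Hence $\tau<1$ and $(1-\tau)^{-1}\le1+\frac{3+s}{4q}=\frac34+\frac1q$.
\end{proof}

\begin{lemma}\label{barrier}
Let $\Gamma(s)=\max\{\frac83s,\,4s-\frac23\}$ and $\overline M=4+2\Gamma(s)$. Then
\begin{equation}\label{N}
\tfrac12M(4-M)\le N\le\tfrac12M(\overline M-M),\qquad N\le2M .
\end{equation}
\end{lemma}

\begin{proof}
The first and last inequalities follow from \eqref{ode} and $0\le g\le M$. Put
\[
\gamma=\frac NM-2+\frac M2=\frac1M\int_0^M(M-g)\,dM .
\]
We must show that $\gamma\le\Gamma$. By \eqref{ax}, $M-g\le s(M+5q)$. Since $s/M$ has a positive limit at $0$, we get $\limsup_{s\to0}\gamma/s\le\frac52<\frac83$. Moreover,
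\[
\frac{d\gamma}{ds}=\frac N{2sM}(M-g-\gamma)\le\frac14(4+2\gamma-M)\Big(M+5q-\frac\gamma s\Big)\le\frac1{16}\Big(9-5s+2\gamma-\frac\gamma s\Big)^2 .
\]
Suppose that there is a first point where $\gamma=\Gamma$. If $s\le\frac12$ there, the right side equals $\frac1{16}(\frac{19+s}3)^2\le\frac{169}{64}<\frac83$. If $s>\frac12$, it equals $\frac1{16}(\frac{11}3+3s+\frac2{3s})^2\le\frac{121}{36}<4$. In both cases it is less than the left derivative of $\Gamma$, which is impossible.
\end{proof}

\subsection{Two Hardy inequalities.}
We cut $[0,M(\pi)]$ at $M=13/4$ into an inner and an outer interval. If $M(\pi)\le13/4$, there is only the inner one.

\begin{lemma}\label{hardy}
Let $I$ be one of these intervals. If $\chi$ is a Lipschitz function of $M\in I$ which vanishes on $\partial I$, then
\[
\int_I\frac KN\chi^2\,dM\le\int_I\chi_M^2\,dM .
\]
\end{lemma}

\begin{proof}
It suffices to find a locally Lipschitz function $Z$, of size $O(1/\operatorname{dist}(M,\partial I))$, with
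\begin{equation}\label{ric}
Z_M-Z^2\ge K/N .
\end{equation}
Indeed, one then expands $\int_I(\chi_M+Z\chi)^2\ge0$ and integrates by parts.

\medskip
\noindent\textbf{Step 1. The inner interval.} We have
\[
\frac KN=\frac4{3N}+\frac1{3(\pi^2-N)},
\]
which decreases in $N$ for $N\le\frac23\pi^2$. Here $N\le2M\le\frac{13}2<\frac23\pi^2$. Since $3(\pi^2-2)>23$, the lower bound in \eqref{N} gives
\[
\frac KN\le\frac8{3M(4-M)}+\frac1{23}.
\]
Let $\chi_0=M(\frac{13}4-M)(10-M)$. On $[0,\frac{13}4]$ its maximum is $22.3\ldots<23$. Hence
\[
-\chi_0''-\frac KN\chi_0\ge\frac{51}2-6M-\frac{8(\frac{13}4-M)(10-M)}{3(4-M)}=\frac{20M^2-85M+92}{6(4-M)}>0,
\]
because $85^2<80\cdot92$. So $Z=-\chi_0'/\chi_0$ satisfies \eqref{ric}.

\medskip
\noindent\textbf{Step 2. The outer interval.} Put $m=M-\frac{13}4$ and $\overline m=\overline M-\frac{13}4$. By \eqref{N},
\begin{equation}\label{Nm}
0<N\le\tfrac12M(\overline m-m).
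\end{equation}
We take
\[
Z=\frac{A(s)}N-\frac1m,\qquad A=\frac{2s}q+\beta,\qquad\beta=\frac{(1-2s)_+}3 .
\]
By \eqref{ode}, inequality \eqref{ric} is equivalent to
\begin{equation}\label{goal}
\frac GN+\frac{2A}m\ge K,
\end{equation}
where
\[
G=2sA'+A(g-2)-A^2=Ag+2s\beta'-\beta\Big(2+\beta+\frac{4s}q\Big).
\]

\medskip
\noindent\emph{Case $s>\frac12$.} Here $G=Ag\ge2s(M-5s)_+$, $\overline m\le8s$, and $qK\le\frac54q+\frac13<1$. If $M\le5$, then $2A/m\ge\frac8{7q}>K$. If $M\ge5$, then $G\ge2sqM=Aq^2M$. By \eqref{Nm},
\[
\frac GN+\frac{2A}m\ge2A\Big(\frac{q^2}{\overline m-m}+\frac1m\Big)\ge\frac{2A(1+q)^2}{\overline m}\ge\frac{(1+q)^2}{2q}.
\]
This exceeds $K$, because $\frac12(1+q)^2-\frac54q-\frac13=\frac1{12}(6q^2-3q+2)>0$.

\medskip
\noindent\emph{Case $s<\frac12$.} Here $\overline m=\frac34+\frac{16}3s$ and $qA=\frac13(1+3s+2s^2)$. We insert $g\ge q(\frac{13}4-5s)+qm$ and $4s/q\le8s$ in the formula for $G$, and obtain
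\[
G\ge G_0+Aqm,\qquad36G_0=11-23s+74s^2-120s^3\ge11-23s+14s^2 .
\]
Thus $G_0>0$, and $G_0\ge\frac18$ for $s\le\frac1{10}$. We claim that
\begin{equation}\label{G0}
G_0\ge A\big(\tfrac14\overline M-q\overline m\big)=A\big(\tfrac14-\tfrac{13}4s+\tfrac{16}3s^2\big).
\end{equation}
The last factor is negative on $[\frac1{10},\frac12]$. On $[0,\frac1{10}]$ it is at most $\frac14$, and $A\le\frac12$ there. This proves \eqref{G0}. Since $m<\overline m$ and $M<\overline M$, it follows that
\[
G\ge\frac m{\overline m}(G_0+Aq\overline m)\ge\frac{AMm}{4\overline m}.
\]
By \eqref{Nm},
\begin{equation}\label{4A}
\frac GN+\frac{2A}m\ge\frac{2A}{\overline m}\Big(\frac m{4(\overline m-m)}+\frac{\overline m-m}m+1\Big)\ge\frac{4A}{\overline m}.
\end{equation}

To bound $K$, note that for $M\ge\frac{13}4$,
\[
N\le M\Big(2+\frac83s-\frac M2\Big)\le\frac{\pi^2}6(1+5s).
\]
Indeed, the second inequality is affine in $s$. At $s=0$ it follows from $\frac{39}{32}<\frac{\pi^2}6$, and at $s=\frac12$ from $\frac{50}9<\frac{7\pi^2}{12}$. So $1-\tau\ge\frac56q$ and $K\le1+\frac2{5q}$. Finally,
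\[
4qA-\overline m\Big(q+\frac25\Big)=\frac{480s^2-163s+17}{60}>0,
\]
because $163^2<4\cdot480\cdot17$. With \eqref{4A}, this proves \eqref{goal}.
\end{proof}

\subsection{The third eigenvalue.}
\begin{proof}[Proof of Proposition \ref{nd}]
It remains to show that $\mu_3>1$. For a smooth symmetric function $\phi$, let
\[
\psi(x)=\frac1x\int_0^x\phi(x,y)\,dy .
\]
Suppose that $\mu_3\le1$. Then the span of the first three eigenfunctions contains $\phi\not\equiv0$ with $\Q(\phi)\le0$ and $\int_I\psi\,dM=0$ for each interval $I$ of Lemma \ref{hardy}.

We have $e^u<v(x)$ in $\Omega$. Poincar\'e's inequality on vertical segments gives $v\int_0^x\phi^2\,dy\le xv\psi^2+\tau\int_0^x\phi_y^2\,dy$. Also $x\psi'=\int_0^x(\phi_x+\frac yx\phi_y)\,dy$, so the Cauchy--Schwarz inequality gives
\[
x\psi'^2\le K\int_0^x\big(\phi_x^2+(1-\tau)\phi_y^2\big)\,dy .
\]
Since $T$ consists of eight copies of $\Omega$,
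\begin{equation}\label{red1}
\frac18\Q(\phi)>\int_0^\pi x\Big(\frac{\psi'^2}K-v\psi^2\Big)dx=\sum_I\int_I\Big(\frac NK\psi_M^2-\psi^2\Big)dM .
\end{equation}
On each $I$ we can write $\psi=\chi_M$ with $\chi=0$ on $\partial I$. By Lemma \ref{hardy},
\[
\Big(\int_I\psi^2\Big)^2=\Big(\int_I\chi\psi_M\Big)^2\le\int_I\frac KN\chi^2\int_I\frac NK\psi_M^2\le\int_I\psi^2\int_I\frac NK\psi_M^2 .
\]
So the right side of \eqref{red1} is non-negative. This contradicts $\Q(\phi)\le0$.
\end{proof}

\section{Existence and Uniqueness of Solutions}
\subsection{The curve of one-peak solutions.}
\begin{proof}[Proof of Theorem \ref{th2}]
Let $\mathcal P_\lambda$ be the set of one-peak solutions of \eqref{eq}. By Theorem A and Corollary \ref{lam}, it is empty unless $2/\pi<\lambda<1$. By Proposition \ref{diag}, it lies in the space $\mathcal X$ of symmetric $C^{2,\alpha}$ functions. Assertion (1) is contained in Lemma \ref{am} and Proposition \ref{diag}.

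The inequality $-u_x/\sin x>0$ on all of $T$ is an open condition in $\mathcal X$. So every solution in $\mathcal X$ close to a one-peak solution has one peak. By Proposition \ref{nd} and the implicit function theorem, each one-peak solution continues in a locally unique way, analytically in $\lambda$.

By the strong maximum principle for $u_x$, a limit of one-peak solutions either has one peak or is constant. It is not constant if $0<\lambda<1$, because then $\Delta+\lambda$ is invertible and the constant solutions are locally unique. Together with Theorem B, this shows that $\#\mathcal P_\lambda$ is finite and independent of $\lambda\in(2/\pi,1)$.

We compute this number as $\lambda\uparrow1$. Since $\mathcal P_1=\emptyset$, all elements of $\mathcal P_\lambda$ tend to zero. The kernel of $\Delta+1$ in $\mathcal X$ is spanned by $\cos x+\cos y$. By the Crandall--Rabinowitz theorem \cite{cr}, the non-constant solutions in $\mathcal X$ near $(\lambda,u)=(1,0)$ form a smooth curve
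\begin{equation}\label{crr}
u=\log\lambda(\delta)+\delta(\cos x+\cos y)+O(\delta^2),\qquad\lambda(0)=1 .
\end{equation}
They have one peak exactly when $\delta>0$. For such $\delta$ we have $\lambda(\delta)<1$. Also $\lambda'(\delta)\ne0$, since otherwise $\partial_\delta u$ would be a non-zero symmetric element of $\ker L$. Hence $\#\mathcal P_\lambda=1$.

As $\rho\downarrow8\pi$, no subsequence of $u_\rho$ converges smoothly, because $\mathcal P_{2/\pi}=\emptyset$. The maximum of $u_\rho$ is at the origin, so Theorem B gives $e^{u_\rho}\rightharpoonup8\pi\delta_0$. This proves (3).

For (2), we use that $J_\rho''$ is equivalent to $\Q$ on $\{\int_Te^u\phi=0\}$, and we decompose by parity. Symmetric functions contribute index one and no kernel, by Proposition~\ref{nd}. By \eqref{odd} and its analogue for $y$, functions odd in $x$ or in $y$ contribute only the kernel spanned by $u_x$ and $u_y$.

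There remain the functions which are even in $x$ and $y$ and odd under $x\leftrightarrow y$. Let $\nu$ be the first eigenvalue of $-L$ on this class. It is the first eigenvalue of a mixed problem in $\Omega$, so it has a normalized eigenfunction $\phi$ with the sign of $X-Y$. Put $\psi=XU_X-YU_Y$. From $[\A,X\partial_X]=2\partial_X^2$ and \eqref{H}, we get
\[
-L\psi=2(U_{YY}-U_{XX})=2(X-Y)(H_X+H_Y).
\]
Therefore $\nu\int_T\phi\psi>0$, and $\nu$ never vanishes along the curve. As $\delta\downarrow0$ in \eqref{crr}, both $\phi$ and $\psi/\delta$ tend to positive multiples of $X-Y$. So $\nu>0$ for small $\delta$, and hence for all $\rho$ by continuity.
\end{proof}

\subsection{The conclusion.}
\begin{proof}[Proof of Theorem \ref{th1}]
By Proposition \ref{red}, a solution either depends on only one of $x$, $y$, or is a translate of a one-peak solution. Lemma \ref{1d} counts the solutions of the first kind, and Theorem \ref{th2} counts those of the second kind.
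\end{proof}

\begin{proof}[Proof of Corollaries \ref{c1} and \ref{c2}]
Solutions with period $(\pi,\pi)$ are the solutions with parameter $\rho/2$ on the square torus generated by $(\pi,\pm\pi)$. Theorems \ref{th1} and \ref{th2} apply to them after a rotation and a dilation. By \cite[Corollary 1.3]{bghjy}, the evenly symmetric solutions blowing up at $(0,0)$ and $(\pi,\pi)$ have this period. This proves Corollary \ref{c1}.

By reflection, the Neumann solutions in $(0,\pi)^2$ are the solutions on $T$ with parameter $4\rho$ which are even in $x$ and $y$. For $2\pi<\rho<\pi^2$, the non-constant ones are the translates of $u_{4\rho}$ whose unique maximum point lies in $\{0,\pi\}^2$. This proves Corollary \ref{c2}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ban} C. Bandle. \emph{Isoperimetric Inequalities and Applications}. Pitman, 1980.
\bibitem{bghjy} D. Bartolucci, C. Gui, Y. Hu, A. Jevnikar, and W. Yang. Mean field equations on tori: existence and uniqueness of evenly symmetric blow-up solutions. arXiv:1902.06934.
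\bibitem{bjly} D. Bartolucci, A. Jevnikar, Y. Lee, and W. Yang. Uniqueness of bubbling solutions of mean field equations. \emph{J. Math. Pures Appl.}, 123:78--126, 2019.
\bibitem{bn} H. Berestycki and L. Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.}, 22:1--37, 1991.
\bibitem{cls} X. Cabr\'e, M. Lucia, and M. Sanch\'on. A mean field equation on a torus: one-dimensional symmetry of solutions. \emph{Comm. Partial Differential Equations}, 30:1315--1330, 2005.
\bibitem{clmp} E. Caglioti, P.-L. Lions, C. Marchioro, and M. Pulvirenti. A special class of stationary flows for two-dimensional Euler equations: a statistical mechanics description. \emph{Comm. Math. Phys.}, 143:501--525, 1992.
\bibitem{car} T. Carleman. Zur Theorie der Minimalfl\"achen. \emph{Math. Z.}, 9:154--160, 1921.
\bibitem{cl} C.-C. Chen and C.-S. Lin. Sharp estimates for solutions of multi-bubbles in compact Riemann surfaces. \emph{Comm. Pure Appl. Math.}, 55:728--771, 2002.
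\bibitem{cz1} Z. Chen and S. Zhang. Exact counting of spherical metrics with one conical singularity on rectangular tori. arXiv:2608.30174.
\bibitem{cz2} Z. Chen and S. Zhang. Uniqueness and nonuniqueness for mean field equations with multiple singularities on flat tori. arXiv:2609.29991.
\bibitem{cgh} Z. Cheng, C. Gui, and Y. Hu. Blow-up solutions for a mean field equation on a flat torus. \emph{Indiana Univ. Math. J.}, 69, 2020.
\bibitem{cr} M. G. Crandall and P. H. Rabinowitz. Bifurcation from simple eigenvalues. \emph{J. Funct. Anal.}, 8:321--340, 1971.
\bibitem{gghl} G. Gu, C. Gui, Y. Hu, and Q. Li. Uniqueness and symmetry for the mean field equation on arbitrary flat tori. \emph{Int. Math. Res. Not.}, 2021.
\bibitem{ghm} C. Gui, F. Hang, and A. Moradifam. The sphere covering inequality and its dual. arXiv:1812.09994.
\bibitem{gm1} C. Gui and A. Moradifam. The sphere covering inequality and its applications. \emph{Invent. Math.}, 214:1169--1204, 2018.
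\bibitem{gm2} C. Gui and A. Moradifam. Symmetry of solutions of a mean field equation on flat tori. \emph{Int. Math. Res. Not.}, 2019; arXiv:1605.06905.
\bibitem{jl} W. J\"ager and S. Luckhaus. On explosions of solutions to a system of partial differential equations modelling chemotaxis. \emph{Trans. Amer. Math. Soc.}, 329:819--824, 1992.
\bibitem{li} Y. Y. Li. Harnack type inequality: the method of moving planes. \emph{Comm. Math. Phys.}, 200:421--444, 1999.
\bibitem{ll1} C.-S. Lin and M. Lucia. Uniqueness of solutions for a mean field equation on torus. \emph{J. Differential Equations}, 229:172--185, 2006.
\bibitem{ll2} C.-S. Lin and M. Lucia. One-dimensional symmetry of periodic minimizers for a mean field equation. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 6:269--290, 2007.
\bibitem{rt} T. Ricciardi and G. Tarantello. On a periodic boundary value problem with exponential nonlinearities. \emph{Differential Integral Equations}, 11:745--753, 1998.
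\bibitem{sch} R. Schaaf. A class of Hamiltonian systems with increasing periods. \emph{J. Reine Angew. Math.}, 363:96--109, 1985.
\bibitem{st} M. Struwe and G. Tarantello. On multivortex solutions in Chern--Simons gauge theory. \emph{Boll. Unione Mat. Ital. Sez. B (8)}, 1:109--121, 1998.
\bibitem{suz} T. Suzuki. Global analysis for a two-dimensional elliptic eigenvalue problem with the exponential nonlinearity. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 9:367--398, 1992.
\bibitem{t} G. Tarantello. Multiple condensate solutions for the Chern--Simons--Higgs theory. \emph{J. Math. Phys.}, 37:3769--3796, 1996.
\bibitem{wid} D. V. Widder. \emph{The Laplace Transform}. Princeton University Press, 1941.
\end{thebibliography}
\end{document}
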